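# The critical damping for blow-up in the planar Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic–elliptic Keller–Segel system in a disc, with source term $\lambda u-f(u)$. We prove that finite-time blow-up occurs for $f(u)=\mu u^\kappa$, for every $\mu>0$ and every $\kappa\in(1,2)$. We also locate the threshold. For $f(u)=\mu u^2\exp(-c\sqrt{\log(e+u)})$, radial solutions can blow up if $c>2\sqrt2$, while all radial solutions are global and bounded if $c\le2\sqrt2$.

## 1. Introduction

In $\Omega=B_R(0)\subset\mathbb R^2$, with homogeneous Neumann boundary conditions, consider
$$
u_t=\Delta u-\nabla\cdot(u\nabla v)+\lambda u-f(u),\qquad 0=\Delta v-q+u,\qquad u(\cdot,0)=u_0. \tag{1}
$$
Here either $q=v$ (the standard model) or $q=|\Omega|^{-1}\int_\Omega u$ (the Jäger–Luckhaus model [7]). Throughout, $\lambda\ge0$, the function $f\in C^1([0,\infty))$ is nonnegative with $f(0)=0$, and $u_0\in C(\overline\Omega)$ is radial, nonnegative and not identically zero.

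We use the standard local theory (see [13, 16, 18]). There is a unique maximal classical solution
$$u\in C(\overline\Omega\times[0,T_{\max}))\cap C^{2,1}(\overline\Omega\times(0,T_{\max})).$$
It is radial, it is positive for $t>0$, and it is unbounded if $T_{\max}<\infty$.

### Previous results

Consider first $f(u)=\mu u^\kappa$ in dimension $d\ge3$. Blow-up was found for certain $\kappa>1$ by Winkler [16, 17] and by Black, Fuest and Lankeit [2]. For the Jäger–Luckhaus model, Fuest [5] reached $\kappa<\min\{2,d/2\}$, and also $\kappa=2$ when $\mu<(d-4)/d$. Liu, Wang and Zhou [10] proved blow-up in $\mathbb R^3$ for $\kappa=2$ in the optimal range $\mu<1/3$.

In the plane, the known results all prevent blow-up. Solutions are global and bounded for:

- $f(u)=\mu u^2$ (Tello and Winkler [13]);
- $f(u)=\mu u^2/\log^p(e+u)$ with $p<1$ (Xiang [18]);
- the same $f$ with $p=1$ (Le [9]).

Xiang [18, Remark 1.2] asked whether blow-up can occur in two dimensions when $1<\kappa<2$. Fuest [4] obtained planar blow-up when the damping coefficient depends on $x$ and vanishes at the origin. To our knowledge, blow-up in (1) was not known for any $\kappa>1$, and boundedness was not known for any $p>1$.

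### New results

For $\xi>1$ put
$$
f_\gamma(\xi)=\xi^2(\log \xi)^{-\gamma}\exp\big(-2\sqrt{2\log\xi}\,\big).
$$

**Theorem 1 (blow-up).** *Assume $\limsup_{\xi\to\infty}f(\xi)/f_4(\xi)<\infty$. Let $8\pi<M_0\le M_1$ and $K>0$. There are $\rho_0\in(0,R/2]$ and $C>0$ with the following property. If $0<\rho<\rho_0$ and*
$$
\int_{B_\rho}u_0\ge M_0,\qquad \int_\Omega u_0\le M_1,\qquad \|u_0\|_\infty\le K\rho^{-2},
$$
*then $T:=T_{\max}\le \rho^2/(2\log(M_0/8\pi))$. Moreover,*
$$
\|u(t)\|_\infty\le C\,\frac{|\log(T-t)|^2}{T-t}\,e^{\sqrt{2|\log(T-t)|}}\qquad(0\le t<T).
$$

**Theorem 2 (boundedness).** *Assume $\liminf_{\xi\to\infty}f(\xi)/f_\gamma(\xi)>0$ for some $\gamma\in[0,\frac12)$. Then every radial solution of (1) is global and bounded.*

Theorem 1 applies to $u_0=\rho^{-2}U(x/\rho)$ for small $\rho$, where $U\ge0$ is any continuous radial function supported in the unit disc with mass greater than $8\pi$. This gives the following.

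**Corollary 3.** *Let $\lambda\ge0$ and $\mu>0$.*

1. *If $f(u)=\mu u^\kappa$ with $1<\kappa<2$, finite-time blow-up occurs for some data of every mass greater than $8\pi$. Thus $\kappa=2$ is the critical exponent in the plane.*
2. *If $f(u)=\mu u^2\exp(-c\sqrt{\log(e+u)})$, the same holds for $c>2\sqrt2$. For $c\le2\sqrt2$, all radial solutions are global and bounded.*
3. *If $f(u)=\mu u^2/\log^p(e+u)$ with any $p>0$, all radial solutions are global and bounded.*

Theorem 2 requires radial symmetry, which [9, 13, 18] do not. We do not decide the case $f\asymp f_\gamma$ with $\frac12\le\gamma<4$, and we do not treat the fully parabolic system.

### Method

Wang and Winkler [14] determine a critical mass for the undamped system as follows. They subtract the homogeneous steady state from the cumulated mass and test with a positive eigenfunction of the adjoint linearization, as in Kaplan's method [8]. Because this weight is decreasing, the Burgers-type nonlinearity has a sign. A comparison argument gives the complementary bound.

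We apply this idea to the *singular* steady state $8\pi\delta_0$, in similarity variables. Up to small errors, the deviation $z$ of the cumulated mass solves
$$
z_\tau=yz_{yy}+(2-y)z_y+\tfrac12zz_y-F,
$$
where $F\ge0$ comes from the damping. The formal adjoint of the linear part has the decreasing eigenfunction $e^{-y}$, with eigenvalue $1$. The corresponding Gaussian moment was used for the undamped equation by Biler and Zienkiewicz [1]; here it locates the scale of concentration. The next eigenfunction, $ye^{-y}$, measures the mass in excess of $8\pi$. We control that excess through logarithmic modifications of the weight.

The following heuristic explains the threshold; it is not used in the proofs. Undamped collapse has height $U\approx e^{\ell}/(T-t)$, where $\ell=\sqrt{2|\log(T-t)|}$ [3, 6, 11, 12]. Its excess mass is about $e^{-\ell}$. Damping removes about $e^\ell f(U)/U^2$ of mass per unit of logarithmic time. The two quantities balance when $f(U)/U^2\approx e^{-2\ell}$.

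## 2. Moment identities

We work on time intervals where $\int_\Omega u\le2\pi M$, with $M\ge4$. The constants $c,C>0$ and those implied by $O(\cdot)$ may change from line to line. They depend only on $R,\lambda,f,M$, and in Section 4 also on $M_0,K$. We write $z_\pm=\max\{\pm z,0\}$ and $r=|x|$.

Fix a radial $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{R/2}$. Put
$$
m(s,t)=\frac1{2\pi}\int_{\Omega\cap\{|x|^2<s\}}\zeta u,\qquad n(s,t)=\frac1{2\pi}\int_{\Omega\cap\{|x|^2<s\}}q .
$$
Since $q\ge0$ and $\int q=\int u$, integration of the elliptic equation gives $|rv_r|\le M$. If $q=v$, it follows that $|v(r)-v(R)|\le M\log(R/r)$. Hence $\|q\|_{L^2}\le C$ in both models, and
$$
|rv_r|\le M,\qquad 0\le n(s,t)\le C\sqrt s,\qquad -rv_r=(m-n)(r^2,t)\ \text{ for }r\le R/2. \tag{2}
$$

For a scale $a>0$, a time $t$ and $y\ge0$, define
$$
z(y)=m(ay,t)-4,\qquad F(y)=\frac a{8\pi}\int_{\Omega\cap\{|x|^2<ay\}}\zeta f(u).
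$$
Both are nondecreasing in $y$, and $-4=z(0)\le z\le M-4$. We write $\langle g,\varphi\rangle=\int_0^\infty g\varphi\,dy$. For $a\le1$ we set
$$
\tau=\log(1/a),\qquad \ell=\sqrt{2\tau}.
$$
A *frame* is a line $a=4(T-t)$ in the $(a,t)$-plane, with $T$ arbitrary, parametrized by $\tau$. The derivative along a frame is $\frac d{d\tau}=\frac a4\partial_t-a\partial_a$, also denoted by a dot.

**Lemma 4.** *Let $\varphi$ be continuous and piecewise $C^1$, with $|\varphi|+|\varphi'|\le Ce^{-y/2}$. For $t>0$ and $a\le1$,*
$$
\frac d{d\tau}\langle z,\varphi\rangle=\big\langle z_y,\ (2-y+\tfrac z2)\varphi-(y\varphi)'\big\rangle-\langle F,\varphi\rangle+O(e^{-\tau/2}).
$$

*Proof.* Let $\psi(y)=\int_y^\infty\varphi$, and write $y=|x|^2/a$ inside integrals over $\Omega$. Then
$$
\langle z+4,\varphi\rangle=\frac1{2\pi}\int_\Omega\zeta u\psi(y),\quad
\langle F,\varphi\rangle=\frac a{8\pi}\int_\Omega\zeta f(u)\psi(y),\quad
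\langle z_y,g\rangle=\frac1{2\pi}\int_\Omega\zeta u g(y).
$$
Test the first equation of (1) with $\zeta\psi(y)\in W^{2,\infty}(\Omega)$, and use
$$
\tfrac a4\Delta\psi(y)=-(y\varphi)',\qquad \tfrac a4\nabla v\cdot\nabla\psi(y)=-\tfrac12rv_r\varphi,\qquad -a\partial_a\psi(y)=-y\varphi .
$$
Substituting $-rv_r=z+4-n$ for $r\le R/2$ gives the main terms.

The term containing $n$ is $O(\sqrt a)$, because $n|\varphi|\le C\sqrt{ay}\,e^{-y/2}$. The growth term $\lambda u$ contributes $O(a)$. All remaining errors come from $r\ge R/2$, where $|\nabla v|\le C$, and are $O(e^{-R^2/(8a)})$. ∎

Let $\varphi_j=y^je^{-y}/j!$ and define
$$
\Phi_j=\langle z,\varphi_j\rangle,\quad F_j=\langle F,\varphi_j\rangle,\quad N_j=\langle z_y,\varphi_j\rangle,\quad Q=\tfrac14\langle z^2,e^{-y}\rangle,\quad d\nu=z_y\,ye^{-y}dy .
$$
The measure $\nu$ is nonnegative and has total mass $N_1$. For $j\ge1$ we have $\varphi_j'=\varphi_{j-1}-\varphi_j$, so
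$$
N_j=\Phi_j-\Phi_{j-1}\in[0,M],\qquad F_j\ge F_{j-1}\ge0 .
$$
Lemma 4 gives
$$
\dot\Phi_j=\big\langle z_y,(1-j+\tfrac z2)\varphi_j\big\rangle-F_j+O(e^{-\tau/2}). \tag{3}
$$
For $j=0$ we integrate by parts. Since $z+z^2/4$ vanishes at $y=0$,
$$
\dot\Phi_0=\Phi_0+Q-F_0+O(e^{-\tau/2}). \tag{4}
$$
For a weight $\varphi=\chi\varphi_1$, Lemma 4 reads
$$
\frac d{d\tau}\langle z,\chi\varphi_1\rangle=\int\big(\tfrac12z\chi-y\chi'\big)d\nu-\langle F,\chi\varphi_1\rangle+O(e^{-\tau/2}). \tag{5}
$$

We use (5) with $\chi=(1+\eta\log y)_+$ and with $\chi=\min\{1,(1+\eta\log y)_+\}$, where $0<\eta\le1$. The error term is uniform in $\eta$. Both choices satisfy $|\chi-1|\le\eta|\log y|$. If $\eta$ is a $C^1$ function of $\tau$, then (5) acquires an extra term bounded by $|\dot\eta|\,\langle|z|,|\log y|\varphi_1\rangle$.

We need three consequences of the monotonicity of $z$. Put $X=|\Phi_0|+N_1$. For $j=1,2$, Fubini's theorem gives
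$$
\int_0^\infty|z(y)-z(1)|(1+y)^je^{-y}dy\le C\int_0^1z_y\,y\,dy+C\int_1^\infty z_y\,y^je^{-y}dy\le C(N_1+N_j).
$$
This also bounds $|z(1)-\Phi_0|$. Therefore
$$
\int_0^\infty|z|(1+y)^je^{-y}dy\le C(X+N_j)\qquad(j=1,2). \tag{6}
$$
Since $z_+$ is nondecreasing and $z_-$ is nonincreasing, (6) implies
$$
z_+(y)\le CXe^y,\qquad z_-(y)\le CX(1+1/y). \tag{7}
$$
Finally, the functions $J(s,t)=\int_0^sm(s',t)\,ds'$ and $I(y)=\int_0^yz$ are convex in $s$ and $y$ respectively. By scaling and Jensen's inequality,
$$
J(ay,t)=a\,(4y+I(y)),\qquad I(1)\le\langle I,e^{-y}\rangle=\Phi_0. \tag{8}
$$

## 3. A comparison lemma

A moment inequality does not bound $m$ precisely enough at a prescribed point, but by (8) it does bound $J$. We therefore apply comparison to $J$.

**Lemma 5.** *Let $0\le t_0<t_1\le T_{\max}$, and suppose $\int_\Omega u\le2\pi M$ on $[t_0,t_1)$. Let $\sigma:[t_0,t_1)\to(0,R^2/4]$ and $\varepsilon:[t_0,t_1)\to(0,1/e]$ be continuous and nonincreasing, with*
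$$
2\lambda\sigma(t)\le\varepsilon(t),\qquad J(\sigma(t),t)\le(4-2\varepsilon(t))\,\sigma(t).
$$
*Then, for $t\in[t_0,t_1)$,*
$$
\|u(t)\|_\infty\le C\Big(\|u(t_0)\|_\infty+\frac1{\sigma(t)}\Big)\frac{\log(1/\varepsilon(t))}{\varepsilon(t)} .
$$

*Proof.* For $0<s<R^2/4$, (1) and (2) give $m_t\le4sm_{ss}+2mm_s+\lambda m$. Integrating in $s$,
$$
J_t\le\mathcal A[J]:=4sJ_{ss}+J_s(J_s-4)+\lambda J .
$$

*The barrier.* Put
$$
\sigma_1=\min\Big\{\sigma,\frac1{\|u(t_0)\|_\infty}\Big\},\qquad b=\frac{\sigma_1\varepsilon}{30\log(1/\varepsilon)},\qquad \bar m=\frac{(4-\varepsilon)s}{b+s},
$$
and let $\bar J=\int_0^s\bar m=(4-\varepsilon)\big(s-b\log(1+s/b)\big)$. The functions $b$ and $\varepsilon$ are nonincreasing, so $\bar J$ is nondecreasing in $t$. For $s\le\sigma$, using $\bar J\le s\bar m$ and $b\le\sigma$,
$$
\mathcal A[\bar J]\le s\bar m\Big(\lambda-\frac{\varepsilon}{b+s}\Big)\le0 .
$$

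*The parabolic boundary.* At $s=0$ we have $J=\bar J=0$. With $\xi=\sigma_1/b$,
$$
4\log(1+\xi)\le4\log(31\varepsilon^{-2})\le30\log(1/\varepsilon)=\varepsilon\xi .
$$
Since $\bar J/s$ increases with $s$, this shows $\bar J\ge(4-2\varepsilon)s$ for $s\ge\sigma_1$. Since $J/s$ is nondecreasing, we get $J\le\bar J$ for $\sigma_1\le s\le\sigma$. At $t=t_0$ and $s\le\sigma_1$ we have $m\le s/(2\sigma_1)\le\bar m$, so $J\le\bar J$ there too.

*Comparison.* Let $\theta>0$. Suppose $J-\bar J$ first reaches $\theta e^{(\lambda+1)t}$ at a point $(s,t)$ with $s\le\sigma(t)$. Then $t>t_0$ and $0<s<\sigma(t)$. At this point $J_s=\bar J_s$ and $J_{ss}\le\bar J_{ss}$. Because $\bar J$ is nondecreasing in time,
$$
(\lambda+1)\theta e^{(\lambda+1)t}\le J_t\le\mathcal A[\bar J]+\lambda\theta e^{(\lambda+1)t},
$$
which is impossible. Thus $J\le\bar J\le2s^2/b$ for $s\le\sigma$.

*The bound on $u$.* For $s\le\sigma/2$ we now have $m(s,t)\le J(2s,t)/s\le8s/b$. Together with $m\le M$ and (2), this gives $\|\nabla v(t)\|_\infty\le Cb(t)^{-1/2}$.

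For $0<h\le1$, the Neumann heat semigroup satisfies
$$
\|e^{h\Delta}g\|_\infty\le Ch^{-1}\|g\|_1,\qquad \|e^{h\Delta}\nabla\cdot\mathbf g\|_\infty\le Ch^{-1/2}\|\mathbf g\|_\infty ,
$$
where $\mathbf g$ is a $C^1$ field tangent to $\partial\Omega$ ([15, Lemma 1.3] and duality). Fix $t$ and let $U=\sup_{[t_0,t]}\|u\|_\infty$. For $t'\in(t_0,t]$ and $0<h\le\min\{1,t'-t_0\}$, Duhamel's formula and $f\ge0$ give
$$
\|u(t')\|_\infty\le e^\lambda\|e^{h\Delta}u(t'-h)\|_\infty+C\sqrt{h/b(t)}\;U .
$$
Take $h=\min\{cb(t),t'-t_0\}$ with $c$ small. Then $U\le C(\|u(t_0)\|_\infty+1/b(t))+U/2$, which proves the lemma. ∎

## 4. Proof of Theorem 1

On $[0,\min\{1,T_{\max}\})$ the mass is at most $e^\lambda M_1=:2\pi M$. Let $\Lambda=1/\log(M_0/8\pi)$. All scales used below are at most $2\Lambda\rho^2$. By taking $\rho_0$ small, we may therefore assume that $\ell$ is as large as needed. Put
$$
\delta=\delta(a)=\ell^{-2}e^{-\ell},\qquad G(t)=\frac1{8\pi}\int_\Omega f(u),
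$$
so that $0\le F\le aG$.

For large $U$, the hypothesis on $f$ gives $\sup_{0<\xi\le U}f(\xi)/\xi\le Cf_4(U)/U$. If $U\ge1/a$, then $f_4(U)/U\le CU\ell^{-8}e^{-2\ell}$. Hence
$$
\|u(t)\|_\infty\le C\ell^4e^\ell/a\quad\Longrightarrow\quad aG(t)\le C'\ell^{-2}\delta . \tag{9}
$$

### Step 1. The initial time

The function
$$
\Phi_0(a,t)=\frac1{2\pi}\int_\Omega\zeta ue^{-|x|^2/a}-4
$$
satisfies $a\partial_a\Phi_0=N_1>0$ and $\Phi_0+4\le a\|u(t)\|_\infty/2$. Also $\Phi_0(\Lambda\rho^2,0)\ge0$. So $\Phi_0(\cdot,0)$ has a unique zero $a_0\le\Lambda\rho^2$, and $\|u_0\|_\infty\le K\Lambda/a_0$.

We claim that
$$
X(a,0)\ge c\qquad(0<a\le2\Lambda\rho^2). \tag{10}
$$
If $a\le6\rho^2/K$, then $\Phi_0\le-1$. Otherwise, consider the annulus $\rho^2/K\le|x|^2\le\rho^2$. It carries mass at least $7\pi$, and on it $|x|^2/a\in[1/(2\Lambda K),K/6]$. Hence $N_1\ge c$. This proves (10).

### Step 2. A shrinking scale

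Let $[0,t^*)$ be the maximal subinterval of $[0,\min\{1,T_{\max}\})$ starting at $0$ on which $\Phi_0(\cdot,t)$ has a zero $a(t)<2a_0$ and
$$
N_1(a(t),t)>\delta(a(t)),\qquad a(t)G(t)<\tfrac14\delta(a(t)). \tag{11}
$$
By (9) and (10), these conditions hold at $t=0$. By the implicit function theorem, $t^*>0$, and $a(t)$ is continuous, and $C^1$ for $t>0$. Differentiating $\Phi_0(a(t),t)=0$ and using (4) and (11), we find
$$
a'(t)=-4\,\frac{N_1+Q-F_0+O(\sqrt a)}{N_1}\le-2\qquad(0<t<t^*). \tag{12}
$$

### Step 3. The damping is small

Fix $t<t^*$ and take $a=a(t)$. Since $\Phi_0=0$, we have $\Phi_1=N_1>\delta$ and
$$
Z:=\langle z_-,e^{-y}\rangle=\langle z_+,e^{-y}\rangle .
$$
Splitting the integral $\langle z_+,\varphi_1\rangle$ at $y=2\ell$ gives $\delta\le2\ell Z+M(2\ell+1)e^{-2\ell}$. Hence $Z\ge\delta/(4\ell)$.

Next we show that $I(\frac12)\le-Z/3$.

- If $z(\frac12)\le0$, the monotonicity of $z_-$ gives $-I(\frac12)\ge\int_0^{1/2}z_-e^{-y}dy\ge(1-e^{-1/2})Z$.
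- If $z(\frac12)>0$, there is $y_0<\frac12$ with $I(y_0)=-\int_0^\infty z_-\le-Z$. Since $I$ is convex and $I(1)\le0$ by (8), we get $I(\frac12)\le-Z/2$.

By (8) and (12), Lemma 5 applies on $[0,t^*)$ with $\sigma=a/2$ and $\varepsilon=\delta/(12\ell)$. Together with (9), it yields
$$
\|u(t)\|_\infty\le C\ell^4e^\ell/a,\qquad aG(t)\le C\ell^{-2}\delta\qquad\big(a=a(t),\ t<t^*\big). \tag{13}
$$

### Step 4. The excess mass persists

Suppose that $t^*<\min\{1,T_{\max}\}$. Since $a(t)\ge8/\|u(t)\|_\infty$, the scale $a(t)$ decreases to some $a^*>0$ as $t\uparrow t^*$. By (13), the second inequality in (11) is still strict at $t^*$. Maximality therefore forces
$$
\Phi_0(a^*,t^*)=0,\qquad N_1(a^*,t^*)=\delta(a^*).
$$

For the rest of this step we work in the frame $a=\alpha(t):=a^*+4(t^*-t)$, $0\le t\le t^*$. By (12), $\alpha(t)\le2a(t)\le2\Lambda\rho^2$. The function $\Gamma(a)=\ell^{-2}\delta/a$ is decreasing for small $a$, and $\Gamma(a/2)\le2\Gamma(a)$. So (13) gives $G(t)\le C\Gamma(\alpha(t))$. Thus, in this frame also,
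$$
0\le F\le C\ell^{-2}\delta .
$$

By (10), $X>2\delta$ at $t=0$. At the final point $\tau^*=\log(1/a^*)$ we have $X=\delta$. So there is $\tau_1<\tau^*$ with
$$
X(\tau_1)=2\delta,\qquad X\le2\delta\ \text{ on }[\tau_1,\tau^*].
$$
All estimates below are on this interval. Define
$$
L=\ell+\log\ell,\qquad\eta=1/L,\qquad\chi=\min\{1,(1+\eta\log y)_+\},\qquad P=\langle z,\chi\varphi_1\rangle .
$$
By (6), $V:=P-\Phi_1=O(\delta/\ell)$. Since $\chi\le\eta e^Ly$, (7) gives
$$
z_-\chi\le C\delta(1+\eta e^L)\le C\ell^{-2}. \tag{14}
$$
We also have $0\le y\chi'\le\eta$ and $|\dot\eta|\le2\ell^{-3}$. Hence (5) and (14) give
$$
\dot P\ge-\eta N_1-C\ell^{-2}\delta . \tag{15}
$$

We next show that $\Phi_0$ is negligible. Subtract (3) with $j=1$ from (5). Using (14) and $z_+(1-\chi)\le z_+(1)\le C\delta$, we obtain
$$
\dot V=-\frac12\int z(1-\chi)\,d\nu+O(\delta/\ell)=\frac12\int z_-\,d\nu+O(\delta/\ell).
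$$
Integration by parts gives $\frac12\int z_-\,d\nu=\frac14\int_0^\infty z_-^2(1-y)e^{-y}dy$. By (6) and (7),
$$
\int_0^\infty z_-^2\,ye^{-y}dy\le C\delta^2,
$$
$$
\int_0^\infty z_+^2e^{-y}dy\le C\delta\,z_+(\ell/2)+\frac{2M}\ell\int_{\ell/2}^\infty z_+\,ye^{-y}dy\le C\delta/\ell .
$$
Therefore $\dot V=Q+O(\delta/\ell)$.

By (4), the function $Y=\Phi_0-V$ satisfies $\dot Y=Y+O(\delta/\ell)$. Moreover $Y=O(\delta/\ell)$ at $\tau^*$. Since $\delta/\ell$ decreases with $\tau$, integration backward from $\tau^*$ gives $Y=O(\delta/\ell)$ on the whole interval. Consequently
$$
\Phi_0=O(\delta/\ell),\qquad N_1=P+O(\delta/\ell),\qquad X=P+O(\delta/\ell).
$$

Now put $p=P/\delta$. We have $-\dot\delta/\delta\ge1/\ell$. So at every point where $p\ge1$, (15) gives
$$
\dot p\ge\Big(\frac1\ell-\frac1L\Big)p-\frac C{\ell^2}\ge\frac{\frac12\log\ell-C}{\ell^2}>0 .
$$
Since $p(\tau_1)=2+O(1/\ell)$, the function $p$ increases on $[\tau_1,\tau^*]$. This contradicts $p(\tau^*)=1+O(1/\ell)$.

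### Step 5. Conclusion

We have shown that $t^*=\min\{1,T_{\max}\}$. By (12), $t^*\le a_0/2\le\Lambda\rho^2/2<1$. Hence $T_{\max}\le\Lambda\rho^2/2$. Moreover, (12) gives $a(t)\ge2(T_{\max}-t)$, and (13) then gives the stated upper bound on $u$. ∎

## 5. Proof of Theorem 2

Under the hypothesis of Theorem 2, $\lambda\xi-f(\xi)\le C-\xi$. Hence $\int_\Omega u\le2\pi M$ on $[0,T_{\max})$ for some $M\ge4$. The theorem follows from an estimate that is uniform over all frames.

**Proposition 6.** *For each $\tau_0\ge0$ there is $\bar\tau>\tau_0$, depending only on $\tau_0,R,\lambda,f,M$, with the following property. Let $\tau_*\ge\bar\tau$, and take any frame in which the times corresponding to $[\tau_0,\tau_*]$ lie in $(0,T_{\max})$. Then $\Phi_0(\tau_*)\le-e^{-\tau_*/4}$.*

*Deduction of Theorem 2.* Fix $t_0\in(0,T_{\max})$ and $\tau_0\ge0$ with $e^{-\tau_0}<4t_0$. Take $\tau_*\ge\bar\tau$ large, and let $a_*=e^{-\tau_*}$. For $t\in[t_0,T_{\max})$, apply the proposition to the frame through $(a_*,t)$. By (8),
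$$
J(a_*,t)\le(4-a_*^{1/4})\,a_* .
$$
Lemma 5, with the constants $\sigma=a_*$ and $\varepsilon=a_*^{1/4}/2$, now bounds $u$ on $[t_0,T_{\max})$. So $T_{\max}=\infty$ and $u$ is bounded. ∎

Apart from the mass bound, the hypothesis on $f$ enters only through the next lemma.

**Lemma 7.** *At every time, and for all $\tau\ge C$,*
$$
Q/\ell+F_0\ge c\,\ell^{-\frac12-\gamma}e^{-\ell}.
$$

*Proof.* Let $\beta=\ell^{\frac12-\gamma}e^{-\ell}$. If $z(\beta)\le-3$, then $Q\ge\frac94\beta e^{-\beta}\ge\beta$, and the claim holds.

Otherwise, $\zeta u$ has mass more than $2\pi$ in the disc $\{|x|^2<a\beta\}$. At least $\pi$ of this mass lies where $u\ge U:=1/(a\beta)$. Note that $2\log U\le\ell^2+2\ell\le(\ell+1)^2$. Since $f_\gamma(\xi)/\xi$ is increasing for large $\xi$,
$$
F_0\ge e^{-\beta}F(\beta)\ge c\,a\,\frac{f_\gamma(U)}U\ge c\,\beta^{-1}\ell^{-2\gamma}e^{-2\ell}=c\,\ell^{-\frac12-\gamma}e^{-\ell}.\qquad∎
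$$

*Proof of Proposition 6.* Suppose that $\Phi_0(\tau_*)>-e^{-\tau_*/4}$. We shall bound $\tau_*$. The numbers $\tau_0',\tau_1,\tau_2,\tau_3$ chosen below depend only on $\tau_0,R,\lambda,f,M$, so we may assume that $\tau_*$ exceeds them. All statements concern $\tau\le\tau_*$.

Fix the integer $k=\max\{6,\lceil M/2\rceil\}$.

### Step 1. A first decay estimate

Since $z\le M-4$, (3) gives
$$
\dot\Phi_k\le-N_k-F_k+Ce^{-\tau/2}. \tag{16}
$$
All $\Phi_j$ are bounded by $M$, so $\int_{\tau_0}^\tau(N_k+F_0)\le C$. Then (4) and $Q\ge0$ give $\int_{\tau_0}^\tau\Phi_0\le C$.

Hölder's inequality for the finite measure $z_ye^{-y}dy$ shows that $N_j\le CN_k^{1/k}$ for $1\le j\le k$. Thus
$$
0\le\Phi_k-\Phi_0\le CN_k^{1/k}. \tag{17}
$$
It follows that $\int_{\tau_0}^\tau\Phi_k\le C+C(\tau-\tau_0)^{1-1/k}$. By (16), $\Phi_k+Ce^{-\tau/2}$ is nonincreasing for a suitable $C$. Hence
$$
\Phi_k(\tau)\le C(\tau-\tau_0)^{-1/k}\qquad(\tau\ge\tau_0+1). \tag{18}
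$$

### Step 2. A monotone quantity that controls all moments

By (18), $\Phi_k\le\frac12$ for $\tau\ge\tau_0+C$. This forces $z(1)\le1$, since otherwise $\Phi_k\ge1-5\int_0^1\varphi_k>\frac12$. Splitting the integral in (3) at $y=1$, we get
$$
\dot\Phi_2\le-\tfrac12N_2+CN_k+Ce^{-\tau/2}.
$$
Let $H=(1-\vartheta)\Phi_k+\vartheta\Phi_2$, where $\vartheta\in(0,\frac12]$ is a small constant. Then
$$
\dot H\le-c(N_2+N_k)+Ce^{-\tau/2},\qquad \tfrac12N_k\le H-\Phi_1\le C(N_2+N_k).
$$
So there is $\tau_0'$ beyond which $H+e^{-\tau/4}$ is nonincreasing. This quantity is positive at $\tau_*$, because $H\ge\Phi_0$. It is therefore positive on $[\tau_0',\tau_*]$.

On this interval, $E:=H+2e^{-\tau/4}$ satisfies $E>|H|$ and, for some constant $c_1>0$,
$$
\dot E\le-c_1(H-\Phi_1)=-c_1\big(E-2e^{-\tau/4}-\Phi_1\big)\le0 . \tag{19}
$$
In particular, $\int_{\tau-1}^\tau N_k\le CE(\tau-1)$ for $\tau\ge\tau_0'+1$.

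By (3) and $F_k\ge F_{k-1}$, we have $\dot N_k\le C$. As $N_k$ is bounded, this implies $N_k(\tau)^2\le C\int_{\tau-1}^\tau N_k$. With (17) we conclude that
$$
\sum_{j=0}^k|\Phi_j(\tau)|\le CE(\tau-1)^{1/(2k)}\qquad(\tau\ge\tau_0'+1). \tag{20}
$$

### Step 3. The main differential inequality

Let $A\ge1$ be a constant, to be fixed at the end of this step. Let $L(\tau)$ be any $C^1$ function with $0\le\dot L\le1/L$, $L\ge12A$ and $L$ sufficiently large. Put
$$
\eta=1/L,\qquad\tilde\eta=\eta-A\eta^2\in[\eta/2,\eta],\qquad\chi=(1+\eta\log y)_+,
$$
$$
W=\langle z,\chi\varphi_1\rangle+\eta\Phi_k-\tilde\eta\Phi_0,\qquad S=N_1+N_k .
$$
The derivatives of $\eta$ and $\tilde\eta$ are at most $\eta^3$ in absolute value. The constants $C$ in this step do not depend on $A$ or $L$.

For $1\le j\le k$ we have $N_j\le CS$. So (6) gives
$$
|W-\Phi_1|\le C\eta(|\Phi_1|+S). \tag{21}
$$
The functions $z$, $F$ and $\chi$ are nondecreasing, and $\langle\chi,\varphi_1\rangle=1+O(\eta)$. Apply Chebyshev's integral inequality with the probability density $\varphi_1$, and use $\Phi_0\le\Phi_1\le\Phi_k$. This gives
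$$
\langle F,\chi\varphi_1\rangle\ge\tfrac12F_0,\qquad W\ge\omega\Phi_1,\quad\text{where }\ \omega=\langle\chi,\varphi_1\rangle+\eta-\tilde\eta\in[\tfrac12,2]. \tag{22}
$$

Now consider a value of $\tau$ at which
$$
z(\sqrt L)\le\eta^2. \tag{23}
$$
For $y\le\sqrt L$ we then have $z_+\chi\le2\eta^2$. For $y\ge\sqrt L$ we have $z_+\chi\le My\le M\eta^2y^{k-1}$, because $k\ge6$. Thus
$$
\int z\chi\,d\nu\le C\eta^2S .
$$
In addition,
$$
\int y\chi'\,d\nu=\eta\,\nu([e^{-L},\infty))\ge\eta N_1-M\eta e^{-L}.
$$
Combining (4), (5), (16) and (22), and using $\eta F_k\ge\tilde\eta F_0$, we obtain
$$
\dot W\le-\eta S-\tilde\eta\Phi_0-\tfrac12(\eta Q+F_0)+C\eta^2(|\Phi_1|+S)+M\eta e^{-L}+Ce^{-\tau/2}.
$$

Since $N_1+\Phi_0=\Phi_1$, we have $-\eta S-\tilde\eta\Phi_0\le-\tilde\eta\Phi_1-A\eta^2S$. By (21), there is a constant $C_2\ge1$, independent of $A$, such that
$$
-\tilde\eta\Phi_1+C\eta^2(|\Phi_1|+S)\le-\tilde\eta W+C_2\eta^2(|W|+S).
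$$
Fix $A=C_2$. Then, whenever (23) holds,
$$
\dot W\le-\eta W+2A\eta^2|W|-\tfrac12(\eta Q+F_0)+M\eta e^{-L}+Ce^{-\tau/2}. \tag{24}
$$

### Step 4. Condition (23) persists

Let $L_1$ be a large constant, and for $\tau\ge\tau_1$ put
$$
L(\tau)=\sqrt{(L_1+4A)^2+2(\tau-\tau_1)}-4A .
$$
Then $\dot L=1/(L+4A)\in[\eta-4A\eta^2,\ \eta-2A\eta^2]$.

By (18), (20), (21) and $H\le\Phi_k$, we can choose $\tau_1\ge\tau_0'+1$, depending on $L_1$ and $\tau_0$, so that
$$
E(\tau_1-1)\le e^{-L_1},\qquad|W(\tau_1)|\le e^{-L_1}.
$$
We also take $\tau_1$ so large that, for $\tau\ge\tau_1$,
$$
L\le\ell,\qquad e^{-\tau/2}\le\eta e^{-L},\qquad 8e^{-\tau/4}\le e^{-L}.
$$
In terms of $w=e^LW$, inequality (24) becomes
$$
\dot w\le6A\eta^2w_-+C\eta-\tfrac12e^L(\eta Q+F_0). \tag{25}
$$

We claim that $E<e^{-L/2}$ on $[\tau_1,\tau_*]$. This holds at $\tau_1$. Suppose that $E\le e^{-L/2}$ on $[\tau_1,\tau']$. On that interval $E(\tau-1)\le e^{-(L(\tau)-1)/2}$, so (7) and (20) give
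$$
z(\sqrt L)\le Ce^{\sqrt L-L/(4k)}\le\eta^2,
$$
provided $L_1$ is large. Thus (23) and (25) hold on $[\tau_1,\tau']$.

In particular, $\dot w\le C\dot L$ wherever $w\ge0$. As $w(\tau_1)\le1$, we get $w\le CL$. By (22), $\Phi_1\le CLe^{-L}$. If $E=e^{-L/2}$ at $\tau'$, then at that point (19) gives
$$
\frac d{d\tau}\big(e^{L/2}E\big)\le\tfrac12\eta-c_1+CLe^{-L/2}<0,
$$
again provided $L_1$ is large. The constants here do not depend on $L_1$. So $E$ cannot reach $e^{-L/2}$ for a first time. This proves the claim, and (25) holds on all of $[\tau_1,\tau_*]$.

### Step 5. The damping exhausts the excess mass

As $\tau\to\infty$ we have $L-\ell\to-4A$. By Lemma 7, for large $\tau$,
$$
e^L(\eta Q+F_0)\ge c\,\ell^{-\frac12-\gamma}.
$$
Because $\gamma<\frac12$, this dominates any fixed multiple of $\eta$. So there is $\tau_2\ge\tau_1$ such that
$$
\dot w\le6A\eta^2w_--\eta\qquad(\tau\ge\tau_2).
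$$
Thus $\dot w\le-\eta/2$ wherever $w\ge-1$. Since $w(\tau_2)\le CL(\tau_2)$ and $\int^\infty\eta\,d\tau=\infty$, there is $\tau_3$ such that $w\le-1$ on $[\tau_3,\tau_*]$.

On this interval, (22) gives $\Phi_1\le-\frac12e^{-L}$. By (19), $E>0$ and $\dot L\le c_1$,
$$
\frac d{d\tau}\big(e^LE\big)\le(\dot L-c_1)e^LE-\frac{c_1}4\le-\frac{c_1}4 .
$$
But $e^LE$ is positive, and it is at most $e^{L(\tau_3)/2}$ at $\tau_3$. Hence
$$
\tau_*<\tau_3+4e^{L(\tau_3)/2}/c_1=:\bar\tau .
$$
This proves Proposition 6, and with it Theorem 2. ∎
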